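\documentclass[11pt]{amsart}
\usepackage{amsfonts, amssymb, amsmath}
\usepackage[hidelinks]{hyperref}
\usepackage[left=25mm,right=25mm,top=38mm,bottom=34mm]{geometry}
\usepackage[utf8]{inputenc}

\newcommand{\spa}{\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\iso}{\xrightarrow{\sim}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}

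\newtheorem{theo}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{cons}[subsection]{Construction}
\numberwithin{equation}{subsection}

\begin{document}

\title{Bounds for the jumping locus of an $F$-isocrystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the divisor where the slopes of an $F$-isocrystal over a smooth proper variety jump is bounded by the cotangent bundle, with an explicit constant depending only on the rank and on $p$. Logarithmic poles are allowed. Over an abelian variety the bound is zero, and this is D'Addezio's theorem on the constancy of the slopes. When there are two generic slopes we determine the optimal constant, for every $p$ and every pair of multiplicities. When there are three, and for the smallest slope of an arbitrary $F$-isocrystal, we determine the optimal power of $p$ in terms of the rank.
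\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this article is the locus where the Newton polygon of an $F$-isocrystal jumps. D'Addezio proved in \cite[Thm.~1.1]{DAd23a} that this locus is empty when the base is an abelian variety. We show that this is the extreme case of a bound which holds over every smooth proper variety.

\spa

Let $X$ be a smooth proper geometrically connected variety over a perfect field $k$ of characteristic $p>0$. Let $D\subseteq X$ be a strict normal crossing divisor, and put $U=X\setminus D$ and $\Omega=\Omega^1_X(\log D)$. We consider overconvergent $F$-isocrystals $\calM$ over $U$ which are \textit{docile}, meaning that their monodromy along $D$ is unipotent. If $D=\emptyset$, these are all the $F$-isocrystals over $X$. By \cite[Thm.~2.3.1]{Kat79} and \cite[Thm.~4.1]{dJO00}, the points of $U$ where the Newton polygon of $\calM$ is not the generic one form a divisor. We write $Z(\calM)$ for its closure in $X$, with the reduced structure. We say that an effective divisor $Z$ is \textit{$c$-bounded} if
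$$H^0\big(X,\Sym^N(\Omega^{\oplus e})(-nZ)\big)\neq 0$$
for some integers $e,n\geq 1$ and $0\leq N\leq cn$. Our main result is the following.

\begin{theo}[Theorems \ref{gen:t}, \ref{first:t}, and \ref{two:t}]\label{i-main:t}
Let $\calM$ be a docile $F$-isocrystal of rank $r$, with generic slopes $s_1<\dots<s_m$ of multiplicities $r_1,\dots,r_m$. The divisor $Z(\calM)$ is $c$-bounded for the following values of $c$.
\begin{itemize}
\item[(i)] In all cases, $c=u^3p^u$, where $u=r-\max(r_1,r_m)$.
\item[(ii)] If $m\leq 3$, $c=3r^3p^{\lfloor r/2\rfloor}$.
\item[(iii)] If $m=2$,
$$c=c(r_1,r_2):=\left(\frac{1}{p^{r_1}-1}+\frac{1}{p^{r_2}-1}\right)^{-1}.$$
In this case one can take $e=1$.
\end{itemize}
\end{theo}

The theorem has the following numerical form. For a polarised variety we write $L_{\max}(\Omega)$ for Langer's invariant $\lim_l p^{-l}\mu_{\max}(F^{l*}\Omega)$, introduced in \cite{Lan04}.

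\begin{coro}[Corollary \ref{num:c}]\label{i-num:c}
Let $c$ be as in Theorem \ref{i-main:t}. If $H$ is an ample divisor on $X$, then
$$Z(\calM)\cdot H^{\dim X-1}\leq c\cdot\max\big(0,L_{\max}(\Omega)\big).$$
In particular, over a curve of genus $g$ the Newton polygon jumps at no more than $c\cdot\max(0,2g-2+\deg D)$ geometric points. Moreover, if $\Omega^\vee$ is generically generated by global sections, every docile $F$-isocrystal over $U$ has constant slopes.
\end{coro}

The last assertion contains \cite[Thm.~1.1]{DAd23a}, which Tsuzuki had proved over finite fields in \cite{Tsu21}, and it applies to semi-abelian varieties as well. Baudin--Patakfalvi--Zhang recently extended D'Addezio's theorem to projective varieties with $\mu_{\max}(\Omega^1_X)\leq 0$, see \cite[Thm.~C]{BPZ26}. Their hypothesis implies $L_{\max}(\Omega^1_X)\leq 0$ by \cite[Thm.~2.1]{MR83}, so their theorem is the case of Corollary \ref{i-num:c} in which $D=\emptyset$ and the right-hand side vanishes. For a curve over a finite field, Tsuzuki bounded the number of jumps in terms of the genus, the rank, and the cardinality of the field \cite[Thm.~3.3]{Tsu21}, and Kedlaya adapted his argument to allow logarithmic poles \cite[Cor.~5.4.4]{Ked20}. That method rests on a congruence between $L$-functions. Our bounds do not depend on the base field, they hold in every dimension, and the one in (iii) is always attained.

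\begin{theo}[Theorem \ref{sharp:t}]\label{i-sharp:t}
For every prime $p$ and all $r_1,r_2\geq 1$, there exist a smooth projective curve of genus $g\geq 2$ over $\bar{\F}_p$ and an $F$-isocrystal over it, with two generic slopes of multiplicities $r_1$ and $r_2$, whose Newton polygon jumps at exactly $c(r_1,r_2)(2g-2)$ points.
\end{theo}

Thus, with two generic slopes, the largest possible value of $\#Z(\calM)/(g-1)$ is the harmonic mean of $p^{r_1}-1$ and $p^{r_2}-1$. For $r_1=r_2$ the extremal number is the one given by the mass formula for Shimura curves (see for example \cite{SZZ12}). The same harmonic mean appears in the point counts of Bassa--Beelen--Garcia--Stichtenoth \cite{BBGS15}.

\spa

Part (ii) of Theorem \ref{i-main:t} comes from a result with no restriction on the number of slopes. Let $Z_1(\calM)$ be the union of the components of $Z(\calM)$ at whose generic point the multiplicity of $s_1$ is less than $r_1$. For an abelian scheme over a curve with positive generic $p$-rank, this is the set where the $p$-rank drops.

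\begin{theo}[Theorem \ref{first:t}]\label{i-first:t}
For every docile $F$-isocrystal $\calM$, the divisor $Z_1(\calM)$ is $3r_1r^2p^{\lfloor r/2\rfloor}$-bounded.
\end{theo}

Since $c(\lfloor r/2\rfloor,\lceil r/2\rceil)\geq (p^{\lfloor r/2\rfloor}-1)/2$, the exponent $\lfloor r/2\rfloor$ cannot be lowered, either here or in Theorem \ref{i-main:t}.(ii). We have not determined the optimal exponent for the whole of $Z(\calM)$ when four or more generic slopes are allowed. Our results place it between $\lfloor r/2\rfloor$ and $r-1$.

\spa

The proofs do not use monodromy groups. For $\calM$ irreducible, we take the largest crystal in the isogeny class of $\calM$ with a prescribed part of smallest slope. It exists thanks to the minimal slope theorem of Tsuzuki and D'Addezio (\cite{Tsu23}, \cite{DAd23b}). By maximality, its reduction modulo $p$ is detected by differentiating its unit-root part, and this bounds it in terms of $\Omega$ (Proposition \ref{reduced:p}). Second fundamental forms are used in this way in \cite{SB98} and \cite{Lan04}, and lattices with bounded reduction play a central role in \cite{ES18}, \cite{Ked20}, and \cite{BPZ26}. We then modify the crystal, by a variant of Katz's constructions in \cite{Kat79}, so that $Z(\calM)$ is cut out by Hasse invariants. In the case of two slopes we obtain the exact constant by multiplying suitable coefficients of a Kodaira--Spencer map. For modular curves this product is a power of the differential studied by Ihara in \cite{Iha74}.

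\section*{Notation}

Our statements are insensitive to an extension of the base field, so we assume that $k$ is algebraically closed. We keep the notation $X,D,U,\Omega$ of the introduction. We write $\eta$ for the generic point of $X$, $\calK$ for its function field, and $F$ for the absolute Frobenius. By \cite[Thm.~6.4.5]{Ked07}, a docile $F$-isocrystal extends uniquely to a locally free convergent log $F$-isocrystal over $(X,D)$ with nilpotent residues. Subquotients, duals, and tensor products of docile objects are docile. Our results also apply to an $F^n$-isocrystal $\calM$, because $\bigoplus_{i=0}^{n-1}F^{i*}\calM$ is an $F$-isocrystal with the same jumping locus and with multiplicities $nr_j$.

\spa

By a \textit{bundle} over a normal variety we mean a reflexive coherent sheaf. A bundle $E$ is determined by its generic fibre $E_\eta$ and by the lattices $E_x\subseteq E_\eta$ at the points $x$ of codimension one. All operations on bundles and all exactness statements are understood in codimension one. A \textit{subbundle} is a saturated subsheaf. We write $E\hookrightarrow E'$ for an injective morphism, which need not be saturated. Connections may have logarithmic poles along $D$, and a subobject is \textit{horizontal} if it is stable under the connection. The bundle $F^*E$ is always endowed with its canonical connection. By Cartier descent, its horizontal subbundles are the $F^*S$ with $S$ a subbundle of $E$.

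\section{Frobenius modules}\label{frob:s}

In this section we work entirely in characteristic $p$. We introduce a way to measure a bundle against $\Omega$ and we apply it to bundles endowed with a connection and a Frobenius.

\begin{defi}
Let $E$ be a bundle over $X$ and let $w\geq 0$. We write $\wt(E)\leq w$ if there exist integers $l\geq 0$ and $e\geq 1$ and a finite Galois extension of $\calK$, with normalisation $g:Y\to X$, with the following property. The bundle $g^*F^{l*}E$ has a filtration by subbundles in which each graded piece embeds into $g^*\Sym^N(\Omega^{\oplus e})$ for some $N\leq p^lw$. For an effective divisor $Z$, we write $\wt(Z)\leq w$ if $\wt(\calO_X(Z))\leq w$.
\end{defi}

\begin{lemm}\label{wt:l}
Let $E$ and $E'$ be bundles over $X$.
\begin{itemize}
\item[(i)] We have $\wt(E)\leq w$ if and only if $\wt(F^*E)\leq pw$.
\item[(ii)] The condition $\wt\leq w$ is stable under extensions. If $\wt(E)\leq w$ and $\wt(E')\leq w'$, then $\wt(E\otimes E')\leq w+w'$.
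\item[(iii)] If $E'\hookrightarrow E$ and $\wt(E)\leq w$, then $\wt(\bigwedge^iE')\leq iw$ for all $i\geq 1$.
\item[(iv)] An effective divisor $Z$ with $\wt(Z)\leq w$ is $w$-bounded.
\end{itemize}
\end{lemm}

\begin{proof}
The $p$-th power map gives $F^*\Sym^N(\Omega^{\oplus e})\hookrightarrow\Sym^{pN}(\Omega^{\oplus e})$. Hence in the definition we are free to increase $l$, as well as $e$ and the Galois extension. This gives (i) and the first part of (ii). For the second part, $\Sym^N(\Omega^{\oplus e})\otimes\Sym^{N'}(\Omega^{\oplus e'})$ is a summand of $\Sym^{N+N'}(\Omega^{\oplus(e+e')})$. For (iii), antisymmetrisation gives $\bigwedge^iE'\hookrightarrow E^{\otimes i}$ and we take the induced filtration. In (iv) we are given a non-zero section of $g^*\big(\Sym^N(\Omega^{\oplus e})(-p^lZ)\big)$ with $N\leq p^lw$. The product of its Galois conjugates is a non-zero section of $\Sym^{N\deg g}(\Omega^{\oplus e})(-p^l\deg(g) Z)$.
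\end{proof}

If $E$ is a bundle endowed with a morphism $\varphi:F^*E\to E$, we also view $\varphi$ as a $p$-linear endomorphism of $E_\eta$. The \textit{stable rank} of $E$ at a point $x$ of codimension at most one is the rank of $\varphi^l:F^{l*}E\to E$ at $x$ for $l\geq \rk E$. It is additive in exact sequences. We write $Z(E)$ for the reduced divisor where the stable rank is smaller than at $\eta$.

\spa

Let $A$ be a bundle of rank $a$ endowed with an injective morphism $\varphi:F^*A\hookrightarrow A$. Then $Z(A)$ is the zero set of $\det\varphi$, so that
\begin{equation}\label{hasse:eq}
\calO_X(Z(A))\hookrightarrow(\det A)^{1-p}.
\end{equation}
We write $V(A)$ for the set of $\calK$-linear maps $\lambda:A_\eta\to\calK^\sep$ such that $\lambda(\varphi v)=\lambda(v)^p$ for all $v$. By Lang's theorem, $V(A)$ is an $\F_p$-vector space of dimension $a$ which spans $A_\eta^\vee\otimes\calK^\sep$.

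\begin{lemm}\label{etale:l}
Let $x\in X$ be a point of codimension one and let $\ord$ be an extension to $\calK^\sep$ of the normalised valuation of $\calK$ at $x$. For $0\neq \lambda\in V(A)$, put $\ord(\lambda)=\min_{v\in A_x}\ord(\lambda(v))$. Then $\ord(\lambda)\geq 0$, and if $x\in Z(A)$ we have
$$\sum_{0\neq\lambda\in V(A)}\ord(\lambda)\geq 1.$$
In particular, $\wt(A)\leq 0$.
\end{lemm}

\begin{proof}
Since $\varphi(A_x)\subseteq A_x$, we have $p\ord(\lambda)\geq\ord(\lambda)$, whence $\ord(\lambda)\geq 0$. A basis of $V(A)$ therefore defines an injection $g^*A\hookrightarrow\calO_Y^{\oplus a}$ over some Galois cover, and $\wt(A)\leq 0$.

As $k(x)$ is infinite, there is $v\in A_x$ such that $\ord(\lambda(v))=\ord(\lambda)$ for all $\lambda\neq 0$. The product $\prod_{\lambda\neq 0}\lambda(v)$ is Galois invariant, so the sum in the statement is an integer. Suppose that it is zero. Then the elements of $V(A)$ have distinct reductions, which give $p^a$ solutions of the equation $\lambda\circ\varphi=\lambda^p$ on $A\otimes k(x)$ with values in $\overline{k(x)}$. This forces the stable rank at $x$ to be $a$, so $x\notin Z(A)$.
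\end{proof}

\begin{defi}
A \textit{Frobenius module} is a bundle $E$ with a connection $\nabla$ and a horizontal morphism $\varphi:F^*E\to E$. It is \textit{reduced} if no non-zero horizontal subspace of $E_\eta$ is killed by a power of $\varphi$. We write $E^{(l)}$ for the subbundle spanned by $\varphi^l(E_\eta)$, and $E^{(\infty)}$ for its value for $l\geq\rk E$.
\end{defi}

The horizontality of $\varphi$ means that $\nabla\circ\varphi=0$ on $E_\eta$. Hence the span of $\varphi(S)$ is horizontal for every subspace $S\subseteq E_\eta$. In particular, all the $E^{(l)}$ are horizontal.

\begin{prop}\label{reduced:p}
If $E$ is a reduced Frobenius module of rank $r$ and $a=\rk E^{(\infty)}$, then $\wt(E)\leq r-a$.
\end{prop}

\begin{proof}
Consider the pairs $(l,S)$, with $0\leq l\leq r$ and $S$ a subbundle of $F^{l*}E$, such that
$$F^{(r-l)*}S\subseteq\ker(\varphi^r:F^{r*}E\to E)\qquad\text{and}\qquad\wt(F^{l*}E/S)\leq p^l(r-a-\rk S).$$
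One such pair is $(r,\ker\varphi^r)$, because the quotient embeds into $E^{(\infty)}$ and $\wt(E^{(\infty)})\leq 0$ by Lemma \ref{etale:l}. Choose a pair with $\rk S$ minimal, and then with $l$ minimal. By Lemma \ref{wt:l}.(i), it suffices to show that $S=0$.

Suppose that $S\neq 0$. Then $S$ is not horizontal. For $l=0$ this holds because $E$ is reduced. For $l>0$, a horizontal $S$ would descend to $F^{(l-1)*}E$, against the minimality of $l$. The second fundamental form $S\to(F^{l*}E/S)\otimes\Omega$ is thus non-zero, and its kernel $S'$ has smaller rank. The bundle $F^{l*}E/S'$ is an extension of $F^{l*}E/S$ by a subsheaf of $(F^{l*}E/S)\otimes\Omega$. Therefore
$$\wt(F^{l*}E/S')\leq p^l(r-a-\rk S)+1\leq p^l(r-a-\rk S'),$$
which contradicts the minimality of $\rk S$.
\end{proof}

The next proposition is the source of the exponent $\lfloor r/2\rfloor$.

\begin{prop}\label{half:p}
Let $E$ be a reduced Frobenius module of rank $r\geq 2$ such that $F^*\det E\simeq\det E$. Then $\wt(Z(E))\leq 3\rk(E^{(\infty)})\,r^2p^{\lfloor r/2\rfloor}$.
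\end{prop}

\begin{proof}
Choose a maximal chain $0=A_0\subsetneq\dots\subsetneq A_t=E^{(\infty)}_\eta$ of $\varphi$-stable subspaces. The linearisation of $\varphi$ is bijective on every subquotient of this chain. Let $E_j\subseteq E$ be the largest horizontal subbundle such that $\varphi^r(E_{j,\eta})\subseteq A_j$. It is stable under $\varphi$ and it meets $E^{(\infty)}_\eta$ in $A_j$. Moreover, $E_0=0$ and $E_t=E$. The quotient $G_j=E_j/E_{j-1}$ is a Frobenius module with $G^{(\infty)}_{j,\eta}=A_j/A_{j-1}$, and it is reduced by the maximality of $E_{j-1}$. Since $Z(E)\leq\sum_jZ(G_j)$, it suffices to prove that $\wt(Z(G))\leq 3r^2p^{\lfloor r/2\rfloor}$ for each $G=G_j$.

By Proposition \ref{reduced:p} we have $\wt(G_i)\leq r$ for all $i$, and by Lemma \ref{etale:l} we have $\wt((\det E)^{-1})\leq 0$. As $(\det G)^{-1}=(\det E)^{-1}\otimes\bigotimes_{i\neq j}\det G_i$, we get
\begin{equation}\label{start:eq}
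\wt((\det G)^{-1})\leq r^2,\qquad \wt(\det S)\leq r^2\quad\text{for every subbundle }S\subseteq G.
\end{equation}

\spa

Write the kernel of $\varphi:F^*G\to G$ as $F^*K$, and put $K_l=K\cap G^{(l)}$ and $Q_l=G^{(l)}/K_l$. The morphism $\varphi$ induces an injection $F^*Q_l\hookrightarrow G^{(l+1)}$ between bundles of the same rank. It follows that $\wt(\det Q_l)\leq r^2$ and that
$$(\det G^{(l+1)})^{-1}\hookrightarrow(\det Q_l)^{-p}=\big((\det G^{(l)})^{-1}\otimes\det K_l\big)^{p}.$$
By (\ref{start:eq}) and induction on $l$, we obtain $\wt((\det G^{(l)})^{-1})\leq(3p^l-2)r^2$. Since $\det G^{(l)}=\det K_l\otimes\det Q_l$, we deduce that
\begin{equation}\label{growth:eq}
\wt((\det Q_l)^{-1})\leq(3p^l-1)r^2,\qquad\wt((\det K_l)^{-1})\leq(3p^l-1)r^2.
\end{equation}

Let $n$ be the smallest integer such that $K_n=0$. If $n=0$, then $\wt(Z(G))\leq(p-1)r^2$ by (\ref{hasse:eq}) and we are done. Otherwise, put $A=Q_{n-1}$ and $a=\rk A$. The projection $G^{(\infty)}=G^{(n)}\to A$ is generically an isomorphism. Thus $\varphi:F^*A\to A$ is injective and $A_\eta$ has no $\varphi$-stable subspace other than $0$ and itself. Since $\varphi$ is nilpotent on $K_{n-1}$ and on $G/G^{(n-1)}$, we have $Z(G)=Z(A)$. By (\ref{hasse:eq}) and (\ref{growth:eq}) we get $\wt(Z(G))\leq 3r^2p^n$. This is enough if $n\leq r/2$.

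\spa

Suppose now that $n>r/2$. The ranks of $K_0\supseteq\dots\supseteq K_{n-1}$ are positive and their sum is $\rk G-a$. If $l_0$ is the number of those which are at least $2$, then $n+l_0\leq r-a$, so that
$$a+l_0\leq r-n<r/2.$$
In particular $l_0<n$, and $K_{n-1}=K_{l_0}$ is a line bundle. It is not horizontal, because $G$ is reduced. As $G^{(n-1)}$ is horizontal, we get a non-zero second fundamental form $\theta:K_{l_0}\to A\otimes\Omega$. Extend $\varphi$ to $A\otimes\Sym\Omega$ by $\varphi(v\otimes\omega)=\varphi(v)\otimes\omega^p$, and put $\nu=1+p+\dots+p^{a-1}$. The assignment
$$b^{\otimes\nu}\longmapsto\theta(b)\wedge\varphi\theta(b)\wedge\dots\wedge\varphi^{a-1}\theta(b)$$
defines a morphism $K_{l_0}^{\otimes\nu}\to\det A\otimes\Sym^\nu\Omega$. It is non-zero. Indeed, choose $b$ and a derivation $\xi$ of $\calK$ such that $v=\theta(b)(\xi)\neq 0$. The vectors $\varphi^iv$ span a non-zero $\varphi$-stable subspace of $A_\eta$, so $v,\dots,\varphi^{a-1}v$ is a basis of $A_\eta$. We obtain $(\det A)^{-1}\hookrightarrow K_{l_0}^{-\nu}\otimes\Sym^\nu\Omega$, and (\ref{growth:eq}) yields $\wt((\det A)^{-1})\leq 3\nu r^2p^{l_0}$. By (\ref{hasse:eq}), we conclude that $\wt(Z(G))\leq 3r^2p^{a+l_0}\leq 3r^2p^{\lfloor r/2\rfloor}$.
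\end{proof}

\section{Horizontal lattices}\label{latt:s}

In this section we attach bundles to a docile $F$-isocrystal $\calM$ and we show that they can be chosen of bounded weight. We keep the notation $r,s_j,r_j$ of Theorem \ref{i-main:t}.

\begin{cons}\label{latt:cons}
Cover $X$ by finitely many affine charts $\Spec R_0$, with étale coordinates $t_1,\dots,t_d$ such that $D$ is defined by the product of some of them. Let $R$ be a $p$-adically complete smooth lift of $R_0$ over $W(k)$, with the Frobenius lift $\sigma(t_i)=t_i^p$. On this chart, $\calM$ is a finite projective $R[1/p]$-module $M_R$ with an integrable logarithmic connection and a horizontal isomorphism $\Phi:\sigma^*M_R\iso M_R$. The completion $R_\eta$ of $R_{(p)}$ is a Cohen ring of $\calK$, and $\sigma$ determines an embedding $R_\eta\to W(\calK^\perf)$. We put
$$M=M_R\otimes_RR_\eta,\qquad\tM=M\otimes_{R_\eta}W(\calK^\perf)=\tM_1\oplus\dots\oplus\tM_m,$$
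where $\tM_j$ is isoclinic of slope $s_j$. We write $\mathrm{pr}:\tM\to\tM_1$ for the projection.

Choose $h\geq 1$ such that all the $hs_j$ are integers. We tensor the rings and modules above with $\Z_p[\pi]$, where $\pi^h=p$ and $\sigma(\pi)=\pi$, without changing the notation, and we write $p^s$ for $\pi^{hs}$. This allows us to \textit{twist} $\Phi$ by $p^{-s}$, which shifts all the slopes and does not affect their jumps. Irreducibility always refers to $\calM$ before this extension of scalars.

A \textit{horizontal lattice} is an $R_\eta$-lattice $\Lambda\subseteq M$ stable under $\nabla$. Such lattices exist because $\nabla$ is topologically quasi-nilpotent. Their finite sums and intersections are horizontal, and so is the lattice $\Phi\Lambda$ spanned by the image of $\Lambda$. We write $\tL\subseteq\tM$ for the lattice spanned by $\Lambda$. Horizontal lattices are the crystals over $\Spec\calK$ in the isogeny class of $\calM$ (see \cite[Prop.~1.3.3]{BM90}). Therefore these notions, as well as the $\calK$-vector space with connection $\Lambda/\pi$, do not depend on the chart.

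For each point $x\in X$ of codimension one, fix a chart containing it and let $R_x$ be the localisation of $R$ at $x$. This is a regular local ring of dimension two with $R_x/\pi=\calO_{X,x}$. The $R_x$-module
$$\Lambda_x=\Lambda\cap(M_R\otimes_RR_x)$$
is finitely generated and reflexive, hence free. For all but finitely many $x$ in a given chart, $\Lambda_x/\pi$ is spanned by a fixed basis of $\Lambda/\pi$. We let $E(\Lambda)$ be the bundle with generic fibre $\Lambda/\pi$ and with stalks $\Lambda_x/\pi$. It inherits a logarithmic connection.
\end{cons}

\begin{lemm}\label{E:l}
Let $\Lambda$ be a horizontal lattice.
\begin{itemize}
\item[(i)] The formation of $E(\Lambda)$ commutes with duals and exterior powers. We have $E(\pi\Lambda)\simeq E(\Lambda)$, and an inclusion $\Lambda'\subseteq\Lambda$ induces a morphism $E(\Lambda')\to E(\Lambda)$.
\item[(ii)] The map $\Phi$ induces a horizontal isomorphism $F^*E(\Lambda)\iso E(\Phi\Lambda)$. Moreover, $F^*\det E(\Lambda)\simeq\det E(\Lambda)$.
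\item[(iii)] If $\Phi\Lambda\subseteq\Lambda$, then $E(\Lambda)$ is a Frobenius module. Its stable rank at a point $x\in U$ of codimension at most one is the multiplicity of the slope $0$ at $x$.
\end{itemize}
\end{lemm}

\begin{proof}
The module $\Lambda_x$ is the unique finite free $R_x$-submodule of $M$ such that $\Lambda_x[1/p]=M_R\otimes R_x$ and $\Lambda_x\otimes R_\eta=\Lambda$. This gives (i), and it shows that $\Phi$ maps $\sigma^*\Lambda_x$ isomorphically onto $(\Phi\Lambda)_x$. The connection induced on $F^*E(\Lambda)$ is the canonical one since $d\sigma$ is divisible by $p$. The lattices $\det\Lambda$ and $\det\Phi\Lambda$ differ by a power of $\pi$, which completes the proof of (ii). For (iii), note that $\Lambda_x\otimes W(k(x)^\perf)$ is a $\Phi$-stable lattice in the fibre of $\calM$ at $x$, with reduction $E(\Lambda)\otimes k(x)^\perf$, and similarly at $\eta$.
\end{proof}

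The construction of a good lattice relies on the following result. It is the case of \cite[Thm.~1.2.2]{DAd23b} in which the ambient object is irreducible. For curves it goes back to \cite{Tsu23}.

\begin{theo}[Tsuzuki, D'Addezio]\label{ms:t}
Let $\calM$ be an irreducible overconvergent $F$-isocrystal with constant slopes over a smooth connected variety. Every non-zero convergent sub-$F$-isocrystal of $\calM$ contains the first step of the slope filtration of $\calM$.
\end{theo}

\begin{lemm}\label{generic:l}
If $\calM$ is irreducible, no non-zero horizontal subspace of $M$ is killed by $\mathrm{pr}$.
\end{lemm}

\begin{proof}
Adjoining $\pi$ replaces $(M,\nabla,\mathrm{pr})$ by a direct sum of copies of itself, so we may argue before the extension of scalars. Take a chart $\Spec R_0$ contained in $U\setminus Z(\calM)$. The restriction of $\calM$ to it is an irreducible overconvergent $F$-isocrystal, by \cite[Thm.~5.2.1 and Prop.~5.3.1]{Ked07}. It has a slope filtration by \cite[Cor.~4.2]{Ked22}. This filtration splits over $W(R_0^\perf)[1/p]$, since the slopes are distinct and the Frobenius of this ring is bijective. Hence $\mathrm{pr}$ is defined over $W(R_0^\perf)[1/p]$.

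The monomials $t^\alpha$ with $\alpha\in(\Z[1/p]\cap[0,1))^d$ form a topological basis of $W(R_0^\perf)$ over $R$, and of $W(\calK^\perf)$ over $R_\eta$. Write $\mathrm{pr}=\sum_\alpha f_\alpha t^\alpha$ with $f_\alpha\in\End(M_R)$, and define
$$N_0=\bigcap_\alpha\ker f_\alpha,\qquad N_{j+1}=\ker\big(N_j\xrightarrow{\nabla}(M_R/N_j)\otimes\Omega^1_R\big).$$
These are kernels of linear maps to torsion-free modules. For rank reasons, the first intersection is a finite one and the sequence stabilises at some submodule $N$. Since $R\to R_\eta$ is flat, $N\otimes R_\eta$ is the largest horizontal subspace of $M$ killed by $\mathrm{pr}$. This subspace is stable under $\Phi$, because $\mathrm{pr}$ commutes with $\Phi$. Thus $N$ is a convergent sub-$F$-isocrystal in which the slope $s_1$ does not occur, and $N=0$ by Theorem \ref{ms:t}.
\end{proof}

\begin{prop}\label{max:p}
Suppose that $\calM$ is irreducible and twist $\Phi$ so that $s_1=0$. Let $\Gamma\subseteq\tM_1$ be a lattice such that $\Phi\Gamma=\Gamma$. There is a largest horizontal lattice $\Lambda$ with $\mathrm{pr}(\Lambda)\subseteq\Gamma$. It satisfies $\Phi\Lambda\subseteq\Lambda$, and the Frobenius module $E(\Lambda)$ is reduced.
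\end{prop}

Lattices $\Gamma$ as in the statement exist because $\tM_1$ is isoclinic of slope $0$.

\begin{proof}
Let $\Lambda$ be the set of $v\in M$ such that $v$ and all its iterated derivatives are sent into $\Gamma$ by $\mathrm{pr}$. This is the largest $\nabla$-stable $R_\eta$-submodule with $\mathrm{pr}(\Lambda)\subseteq\Gamma$. It contains a multiple of any given horizontal lattice, and by Lemma \ref{generic:l} it contains no line. As $R_\eta$ is a complete discrete valuation ring, $\Lambda$ is a lattice. We have $\mathrm{pr}(\Phi\Lambda)\subseteq\Phi\Gamma=\Gamma$, so $\Phi\Lambda\subseteq\Lambda$ by maximality.

By Fitting's lemma, $\tL=(\tL\cap\tM_1)\oplus(\tL\cap\ker\mathrm{pr})$, and $\Phi$ is bijective on the first summand. Let $S\subseteq\Lambda/\pi$ be a horizontal subspace killed by a power of $\varphi$, and let $\Lambda_S\subseteq\Lambda$ be its preimage. Then $S$ lies in the reduction of the second summand, so $\mathrm{pr}(\Lambda_S)\subseteq\pi\Gamma$. By maximality $\pi^{-1}\Lambda_S\subseteq\Lambda$, which means that $S=0$.
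\end{proof}

To treat the other slopes, we need lattices whose Hodge polygon is equal to the Newton polygon. We say that a finitely generated submodule $\Gamma\subseteq\tM$ is \textit{adapted} if it is the sum of the $\Gamma_j=\Gamma\cap\tM_j$ and $\Phi\Gamma_j=p^{s_j}\Gamma_j$ for all $j$. The same definition applies to the other $F$-isocrystals over $\calK^\perf$ considered below. Sums of adapted submodules, their images under morphisms, and duals of adapted lattices are adapted. A horizontal lattice $\Lambda$ is \textit{adapted} if $\tL$ is. Let $\mu_1\leq\dots\leq\mu_r$ be the generic slopes repeated with multiplicity, and put $c_l=\mu_1+\dots+\mu_l$, with $c_0=0$.

\begin{lemm}\label{adapted:l}
For every lattice $\Gamma\subseteq\tM$, the lattice $\bigcap_{l=0}^{r-1}p^{-c_l}\Phi^l\Gamma$ is adapted.
\end{lemm}

\begin{proof}
The dual lattice is $\sum_{l=0}^{r-1}p^{c_l}\Phi^l\Gamma^\vee$. It is therefore enough to show that, for each $v\in\tM^\vee$, the vectors $p^{c_l}\Phi^lv$ with $0\leq l<r$ span an adapted submodule.

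Let $\calD$ be the ring of twisted polynomials in $\Phi$ over the field of scalars of $\tM$, and write $\calD v=\calD/\calD P_0$. The slopes of $\calD v$ form a sub-multiset of $\{-\mu_1,\dots,-\mu_r\}$. Multiply $P_0$ on the left by $\Phi-p^{-\mu}$ for each missing slope $-\mu$, and normalise the constant term. We get a polynomial $P=1+a_1\Phi+\dots+a_r\Phi^r$ such that $\calD/\calD P$ surjects onto $\calD v$ and has slopes $-\mu_1,\dots,-\mu_r$. These slopes are computed by the Newton polygon of $P$, so $a_l/p^{c_l}$ is integral for all $l$ and it is a unit for $l=r$.

Put $e_l=p^{c_l}\Phi^l\in\calD/\calD P$. By the above, $(e_0,\dots,e_{r-1})$ and $(e_1,\dots,e_r)$ are bases of the same lattice, and $\Phi e_{l-1}=p^{-\mu_l}e_l$. The Hodge polygon of this lattice is thus equal to its Newton polygon. By the Hodge--Newton decomposition (\cite[Thm.~1.6.1]{Kat79}, see \cite[Ch.~14]{Ked10} for general coefficients), the lattice is adapted. Hence so is its image in $\tM^\vee$.
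\end{proof}

\begin{prop}\label{adapted:p}
Suppose that $\calM$ is irreducible and that $u=r-r_1$ is positive. There exists an adapted horizontal lattice $\Lambda'$ such that $\wt(E(\Lambda'))\leq up^{u-1}$.
\end{prop}

\begin{proof}
Twist so that $s_1=0$ and take $\Lambda$ as in Proposition \ref{max:p}. By Proposition \ref{reduced:p} we have $\wt(E(\Lambda))\leq u$. Since $c_0=\dots=c_{r_1}=0$ and $\Phi\Lambda\subseteq\Lambda$, we have
$$\bigcap_{l=0}^{r-1}p^{-c_l}\Phi^l\tL=\Phi^{r_1}\tL',\qquad\text{where}\quad\Lambda'=\bigcap_{l=0}^{u-1}p^{-c_{r_1+l}}\Phi^l\Lambda.$$
By Lemma \ref{adapted:l}, the lattice $\Phi^{r_1}\tL'$ is adapted, hence so is $\Lambda'$. By Lemma \ref{E:l}, the inclusions of $\Lambda'$ into the terms of the intersection induce a morphism $E(\Lambda')\to\bigoplus_{l=0}^{u-1}F^{l*}E(\Lambda)$. It is injective, since an element divisible by $\pi$ in every term is divisible by $\pi$ in $\Lambda'$. We conclude by Lemma \ref{wt:l}.
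\end{proof}

\section{The jumping divisor}\label{jump:s}

We can now prove the bounds announced in the introduction. Throughout this section $\calM$ is a docile $F$-isocrystal. We will use that $Z(\calM^\vee)=Z(\calM)$ and that $Z(\calM)\leq\sum_\alpha Z(\calM_\alpha)$, where the $\calM_\alpha$ are the irreducible constituents of $\calM$. By \cite[Thm.~2.3.1]{Kat79}, the Newton polygon at a point of $U$ lies on or above the generic one and has the same endpoints. By convexity, the two coincide as soon as the former passes through all the vertices of the latter. In particular, generically isoclinic constituents have no jumps.

\begin{theo}\label{gen:t}
If $u=r-\max(r_1,r_m)$, then $Z(\calM)$ is $u^3p^u$-bounded.
\end{theo}

\begin{proof}
By duality we may assume that $u=r-r_1$. We prove that $\wt(Z(\calM))\leq u^3p^u$. If $u_\alpha$ is the rank of $\calM_\alpha$ minus the multiplicity of its smallest generic slope, then $\sum_\alpha u_\alpha\leq u$. As the function $u\mapsto u^3p^u$ is increasing and superadditive, we may assume that $\calM$ is irreducible and $u>0$. Take $\Lambda'$ as in Proposition \ref{adapted:p} and put $E=E(\Lambda')$.

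Let $(i,c_i)$ be a vertex of the generic polygon with $0<i<r$, so that $i\geq r_1$. The operator $p^{-c_i}\bigwedge^i\Phi$ preserves $\bigwedge^i\Lambda'$, and it has the generic slope $0$ with multiplicity one. Since $\Lambda'$ is adapted, the induced Frobenius $\varphi$ of $\bigwedge^iE$ has generic rank one and is not nilpotent. Write its kernel as $F^*K$ and put $A_i=(\bigwedge^iE)/K$. This is a line bundle with an injective Frobenius. By Lemma \ref{E:l}.(iii), a point $x\in U$ of codimension one lies in $Z(A_i)$ if and only if the polygon at $x$ misses $(i,c_i)$. Hence $Z(\calM)\leq\sum_iZ(A_i)$.

We have $A_i^{-1}\hookrightarrow\bigwedge^{r-i}E\otimes(\det E)^{-1}$, and $(\det E)^{p-1}$ is trivial. Thus (\ref{hasse:eq}) gives $\calO_X(Z(A_i))\hookrightarrow(\bigwedge^{r-i}E)^{\otimes(p-1)}$. Summing over the vertices, we obtain
$$\wt(Z(\calM))\leq(p-1)\,up^{u-1}\sum_{i=r_1}^{r-1}(r-i)\leq u^3p^u.$$
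The theorem follows from Lemma \ref{wt:l}.(iv).
\end{proof}

\begin{theo}\label{first:t}
The divisor $Z_1(\calM)$ is $3r_1r^2p^{\lfloor r/2\rfloor}$-bounded. If $m\leq 3$, then $Z(\calM)$ is $3r^3p^{\lfloor r/2\rfloor}$-bounded.
\end{theo}

\begin{proof}
We claim that $\wt(Z_1(\calM))\leq 3r_1r^2p^{\lfloor r/2\rfloor}$. We have $Z_1(\calM)\leq\sum Z_1(\calM_\alpha)$, where the sum runs over the constituents in which the slope $s_1$ occurs generically, and the multiplicities of $s_1$ in these add up to $r_1$. We may therefore assume that $\calM$ is irreducible of rank $r\geq 2$. For $\Lambda$ as in Proposition \ref{max:p}, Lemma \ref{E:l} shows that $Z_1(\calM)\leq Z(E(\Lambda))$ and that Proposition \ref{half:p} applies. This proves the claim.

If $m$ is $2$ or $3$, the inner vertices of the generic polygon have abscissa $r_1$ or $r-r_m$. Hence $Z(\calM)\leq Z_1(\calM)+Z_1(\calM^\vee)$, and we conclude because $r_1+r_m\leq r$.
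\end{proof}

With two slopes we do not use weights. We construct the differential form directly and we estimate its order of vanishing with Lemma \ref{etale:l}. The construction needs an elementary fact on pairings.

\begin{lemm}\label{hall:l}
Let $V_1$ and $V_2$ be non-zero finite-dimensional $\F_p$-vector spaces, and let $\beta$ be a bi-additive map from $V_1\times V_2$ to an abelian group, with trivial left and right kernels. There exists a non-empty finite multiset $\Sigma$ of pairs $(\lambda,\mu)$ with $\beta(\lambda,\mu)\neq 0$, in which all the non-zero $\lambda\in V_1$ occur equally often and all the non-zero $\mu\in V_2$ occur equally often.
\end{lemm}

\begin{proof}
Put $n_j=\#V_j-1$. Take $n_2$ copies of each non-zero $\lambda$ and $n_1$ copies of each non-zero $\mu$, and join a copy of $\lambda$ to a copy of $\mu$ when $\beta(\lambda,\mu)\neq 0$. We need a perfect matching in this bipartite graph. By Hall's theorem, it suffices to show that every non-empty $T\subseteq V_1\setminus\{0\}$ satisfies
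$$\frac{\#T}{n_1}+\frac{\#T^\perp-1}{n_2}\leq 1.$$
This is clear if $T^\perp=0$. Otherwise, $T^\perp$ is a proper subspace of $V_2$ and $T$ lies in a proper subspace of $V_1$, so both terms are less than $1/p$.
\end{proof}

\begin{theo}\label{two:t}
If $m=2$, then $H^0\big(X,(\Sym^N\Omega)(-nZ(\calM))\big)\neq 0$ for some $n\geq 1$ and $N\leq c(r_1,r_2)\,n$.
\end{theo}

\begin{proof}
Suppose first that $\calM$ is irreducible, and twist so that the slopes are $0$ and $\delta>0$. We twist the Frobenius of $\calM^\vee$ by $p^\delta$, so that its slopes are again $0$ and $\delta$.

Let $\Lambda$ be an adapted horizontal lattice, with $\tL=\Lambda_1\oplus\Lambda_2$, and put $E=E(\Lambda)$. Both $E$ and $E^\vee$ are Frobenius modules. The Frobenius of $E$ is bijective on $\Lambda_1/\pi$ and zero on $\Lambda_2/\pi$. Its kernel is therefore $F^*K$, for a subbundle $K$ with $K_\eta\otimes\calK^\perf=\Lambda_2/\pi$. In the same way, the kernel of the Frobenius of $E^\vee$ is $F^*K^\perp$. The bundles
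$$A=E/K,\qquad B=E^\vee/K^\perp=K^\vee$$
have ranks $r_1$ and $r_2$, and their Frobenius morphisms are injective. At a generic point of $Z(\calM)$ the multiplicities of both slopes drop, so $Z(\calM)\leq Z(A)$ and $Z(\calM)\leq Z(B)$ by Lemma \ref{E:l}.(iii). The second fundamental form $\theta:K\to A\otimes\Omega$ is a section of $A\otimes B\otimes\Omega$. It defines a Galois-equivariant pairing
$$\beta:V(A)\times V(B)\to\Omega_\eta\otimes\calK^\sep,\qquad\beta(\lambda,\mu)=(\lambda\otimes\mu)(\theta).$$
Replacing $\Lambda$ by $\Lambda^\vee$ exchanges the two factors and changes the sign of $\beta$.

\spa

We claim that $\Lambda$ can be chosen so that both kernels of $\beta$ are trivial. By Proposition \ref{adapted:p} there is an adapted horizontal lattice $\Lambda^0$. Consider all the adapted horizontal lattices $\Lambda$ with $\Lambda_1\subseteq\Lambda^0_1$ and $\Lambda_2\supseteq\Lambda^0_2$. By Proposition \ref{max:p}, applied to $\calM$ and to $\calM^\vee$, they are contained in a fixed lattice and so are their duals. We may thus choose one for which the sum of the lengths of $\Lambda^0_1/\Lambda_1$ and $\Lambda_2/\Lambda^0_2$ is maximal.

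Let $T\subseteq V(B)\subseteq K_\eta\otimes\calK^\sep$ be the right kernel of $\beta$ and let $\mu\in T$. As $V(A)$ spans the dual of $A$, we have $\theta(\mu)=0$, which means that $\nabla\mu$ is orthogonal to $K^\perp$. For $f\in E^\vee_\eta$ we also have
$$\langle\nabla\mu,\varphi f\rangle=d\langle\mu,\varphi f\rangle=d\big(\langle\mu,f\rangle^p\big)=0.$$
Since $K^\perp_\eta$ and $\varphi(E^\vee_\eta)$ span $E^\vee_\eta$, it follows that $\nabla\mu=0$. The span of $T$ is Galois stable, so it descends to a horizontal subspace $S\subseteq K_\eta$. The elements of $V(B)$ are fixed by the reduction of $p^{-\delta}\Phi$, hence $S\otimes\calK^\perf\subseteq\Lambda_2/\pi$ is preserved by this operator. If $\Lambda_S\subseteq\Lambda$ is the preimage of $S$, then $\pi^{-1}\Lambda_S$ is an adapted horizontal lattice. Its first component is $\Lambda_1$ and its second component contains $\Lambda_2$ with colength $\dim S$. By maximality, $T=0$. The same argument applied to $\Lambda^\vee$ shows that the left kernel is trivial, and the claim is proved.

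\spa

Let $\Sigma$ be a multiset as in Lemma \ref{hall:l}. Replacing it by the sum of its Galois conjugates, we may assume that it is Galois invariant. If $N$ is its cardinality, then
$$\omega=\prod_{(\lambda,\mu)\in\Sigma}\beta(\lambda,\mu)$$
is a non-zero element of $\Sym^N\Omega_\eta$. Let $x$ and $\ord$ be as in Lemma \ref{etale:l}, and measure the order of a form in a basis of $\Omega_x$. Since $\theta$ is regular at $x$, we have $\ord\beta(\lambda,\mu)\geq\ord(\lambda)+\ord(\mu)$. Therefore
$$\ord(\omega)\geq\frac{N}{p^{r_1}-1}\sum_{\lambda\neq 0}\ord(\lambda)+\frac{N}{p^{r_2}-1}\sum_{\mu\neq 0}\ord(\mu).$$
By Lemma \ref{etale:l}, the right-hand side is always non-negative, and it is at least $N/c(r_1,r_2)$ if $x\in Z(\calM)$. Thus, for every sufficiently divisible $n$, a power of $\omega$ is a global section of $\Sym^{c(r_1,r_2)n}\Omega$ vanishing along $nZ(\calM)$.

\spa

In general, let $(r_{1,\alpha},r_{2,\alpha})$ be the multiplicities of the constituents of $\calM$ which are not generically isoclinic. Multiplying the sections just constructed, for a common $n$, we get a non-zero section of degree $n\sum_\alpha c(r_{1,\alpha},r_{2,\alpha})$ which vanishes along $nZ(\calM)$. The function $a\mapsto p^a-1$ is increasing and superadditive. So is $(y,z)\mapsto yz/(y+z)$, being increasing, concave, and homogeneous of degree one. Hence $\sum_\alpha c(r_{1,\alpha},r_{2,\alpha})\leq c(r_1,r_2)$, which ends the proof.
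\end{proof}

It remains to pass from sections to numerical statements.

\begin{coro}\label{num:c}
Let $c$ be one of the constants of Theorem \ref{i-main:t} which apply to $\calM$.
\begin{itemize}
\item[(i)] If $H$ is ample, then $Z(\calM)\cdot H^{\dim X-1}\leq c\cdot\max(0,L_{\max}(\Omega))$.
\item[(ii)] If $\Omega^\vee$ is generically generated by global sections, then $\calM$ has constant slopes.
\end{itemize}
\end{coro}

\begin{proof}
Let $\omega$ be a non-zero section of $\Sym^N(\Omega^{\oplus e})(-nZ(\calM))$ with $N\leq cn$. By \cite[Thm.~2.7]{Lan04}, for $l$ large the Harder--Narasimhan quotients of $F^{l*}\Omega$ are strongly semistable, of slope at most $p^lL_{\max}(\Omega)$. Tensor products of symmetric powers of strongly semistable bundles are semistable by \cite[Thm.~3.23]{RR84}. Hence $\mu_{\max}(F^{l*}\Sym^N(\Omega^{\oplus e}))\leq Np^lL_{\max}(\Omega)$. As $F^{l*}\omega$ embeds $\calO_X(p^lnZ(\calM))$ into this bundle, we get (i).

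For (ii), view $\omega$ as a polynomial function of $e$ logarithmic vector fields. Choose a closed point where $\omega\neq 0$ and where $\Omega^\vee$ is globally generated. There are global sections $\xi_1,\dots,\xi_e$ of $\Omega^\vee$ such that the regular function $\omega(\xi_1,\dots,\xi_e)$ is non-zero at this point. This function is constant and it vanishes on $Z(\calM)$, so $Z(\calM)=\emptyset$.
\end{proof}

Part (ii) applies to a semi-abelian variety $U$, compactified as a $(\mathbb{P}^1)^t$-bundle over its abelian quotient, because the invariant vector fields extend to logarithmic ones.

\section{Extremal curves}\label{sharp:s}

In this last section we show that the constant of Theorem \ref{two:t} cannot be improved. The examples are one-dimensional strata in the flag bundle over a unitary Shimura variety. The use of flag bundles to obtain such strata is due to Ekedahl--van der Geer \cite{EvdG09}.

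\begin{theo}\label{sharp:t}
For all $r_1,r_2\geq 1$ there exist a smooth projective connected curve $X$ of genus $g\geq 2$ over $\bar{\F}_p$ and an $F$-isocrystal $\calM$ over $X$, with two generic slopes of multiplicities $r_1$ and $r_2$, such that $\#Z(\calM)=c(r_1,r_2)(2g-2)$.
\end{theo}

\begin{proof}
Put $n=\gcd(r_1,r_2)$, $q=p^n$, $\rho_j=r_j/n$, and $\rho=\rho_1+\rho_2$. Choose $0<d<\rho$ such that $\rho_1d\equiv 1\pmod\rho$. Then $\rho_2d\equiv-1\pmod\rho$.

\spa

\textit{The Shimura variety.} Choose a totally real field different from $\Q$, unramified at $p$, with a prime $\mathfrak{p}$ of residue degree $n$. Take its compositum with an imaginary quadratic field in which $p$ splits. Over this CM field, take a Hermitian space of dimension $\rho$ with signature $(d,\rho-d)$ at one embedding inducing $\mathfrak{p}$ and $(0,\rho)$ at all the others. Here we use the CM type coming from the quadratic field and a fixed embedding $\bar{\Q}\to\bar{\Q}_p$. Let $S$ be the fibre over $\bar{\F}_p$ of the associated PEL moduli space, with hyperspecial level at $p$ and small level away from $p$. It is smooth and quasi-projective by \cite[§5]{Kot92}. It is also proper, by the semistable reduction theorem. Indeed, every embedding of the CM field would occur in the Lie algebra of a non-zero toric part, and the signature $(0,\rho)$ excludes this.

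The universal $p$-divisible group has a factor $\calG$ above $\mathfrak{p}$ of height $n\rho$ and dimension $d$, on whose Lie algebra $W(\F_q)$ acts through a single embedding. The other factors are étale, multiplicative, or dual to $\calG$. The contravariant Dieudonné crystal of $\calG$ decomposes as $\DD=\bigoplus_{i\in\Z/n}\DD_i$, with each $\DD_i$ of rank $\rho$. We number the summands so that the Hodge bundle $\omega$, of rank $d$, lies in the de Rham bundle $H$ of $\DD_0$. By the theories of Serre--Tate and Grothendieck--Messing, the Kodaira--Spencer map $T_S\to\Hom(\omega,H/\omega)$ is an isomorphism. The Frobenius $F^*\DD_i\to\DD_{i+1}$ is an isomorphism for $i\neq 0$. Hence, if $\Phi$ denotes its $n$-th iterate on $\DD_0$, the maps $\Phi$ and $p\Phi^{-1}$ induce a horizontal exact sequence
\begin{equation}\label{zip:eq}
0\to F^{n*}(H/\omega)\to H\to F^{n*}\omega\to 0.
\end{equation}

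\spa

\textit{The curve.} Let $S'\to S$ be the bundle of complete flags $P_\bullet$ in $H$ such that $P_d=\omega$. Put $L_j=P_j/P_{j-1}$, with indices read modulo $\rho$. The flags induced by $P_\bullet$ on the outer terms of (\ref{zip:eq}) define a second complete flag $P'_\bullet$ in $H$. This flag is horizontal, and $P'_j/P'_{j-1}\simeq L_{j+d}^{q}$. Let $X'\subseteq S'$ be the closed subscheme where $P_j=P'_j$ for all $j\geq 2$, and let $Z'\subseteq X'$ be the one where $P_\bullet=P'_\bullet$.

The scheme $Z'$ is not empty. Indeed, consider the Dieudonné module whose component of index $0$ has a basis $e_1,\dots,e_\rho$ with $\Phi e_j=e_{j-d}$, where we set $e_{j-\rho}=pe_j$. Its standard flag satisfies $P_\bullet=P'_\bullet$. Its reduction modulo $p$ occurs at some point of $S$, because all the Ekedahl--Oort strata of $S$ are non-empty by \cite[Thm.~2]{VW13}.

Let $y\in X'$ be a closed point. Since $P'_\bullet$ is horizontal, there is a basis of $H$ in a neighbourhood of $y$ in $S'$ for which $P'_\bullet$ is the standard flag and the connection matrix vanishes at $y$. In this basis, $P_\bullet$ defines a morphism to the flag variety of $\bar{\F}_p^{\,\rho}$. Its differential at $y$ is the Kodaira--Spencer map of $P_\bullet$. This map is bijective, because it is so on $T_{S'/S}$ and on $T_S$, so the morphism is étale at $y$. Now $Z'$ is the preimage of the standard flag, and $X'$ is the preimage of the projective line of flags which are standard in degrees $j\geq 2$. Therefore $X'$ is a smooth curve, $Z'$ is reduced, and the Kodaira--Spencer map identifies $T_{X'}$ with $\Hom(L_1,L_2)$.

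Let $X$ be a connected component of $X'$ which meets $Z'$. Put $z=\#(X\cap Z')$ and $\ell_j=\deg L_j|_X$. The maps $P_1\to P'_2/P'_1$ and $P'_1\to P_2/P_1$ have simple zeros along $X\cap Z'$ and no other zeros. Thus
$$\ell_1=q\ell_{2+d}-z,\qquad\ell_2=q\ell_{1+d}+z,\qquad\ell_j=q\ell_{j+d}\quad(j\not\equiv 1,2).$$
Since $2+\rho_2d\equiv 1$ and $1+\rho_1d\equiv 2$, these relations give $\ell_1=q^{\rho_2}\ell_1-z$ and $\ell_2=q^{\rho_1}\ell_2+z$. We deduce that
$$2g-2=\ell_1-\ell_2=\frac{z}{p^{r_2}-1}+\frac{z}{p^{r_1}-1}=\frac{z}{c(r_1,r_2)}>0.$$

\spa

\textit{The slopes.} Let $y\in X$ be a closed point. The preimages of the $P_j$ in the Dieudonné module $\DD_{0,y}$ extend to a lattice chain $(\calP_j)_{j\in\Z}$ with $\calP_{j-\rho}=p\calP_j$. The $P'_j$ give in the same way a chain $\calP'_\bullet$, and $\Phi\calP_{j+d}=\calP'_j$ by construction. Choose a basis $e_1,\dots,e_\rho$ such that $\calP_j$ is spanned by the $e_i$ with $i\leq j$, where again $e_{i-\rho}=pe_i$. Let $I$ be the Iwahori subgroup which stabilises every $\calP_j$, let $\tau$ be the matrix $e_j\mapsto e_{j-d}$, and let $t$ be the transposition of $e_1$ and $e_2$.

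If $y\in Z'$, then $\Phi^\rho\calP_0=p^d\calP_0$ and $\Phi$ is isoclinic. If $y\notin Z'$, the matrix of $\Phi$ lies in $IwI$, where $w=t\tau$ has length one in the extended affine Weyl group. The permutation underlying $w$ has two cycles, of lengths $\rho_1$ and $\rho_2$. Their slopes are $d_1/\rho_1$ and $d_2/\rho_2$ for some integers with $d_1+d_2=d$, and they are distinct because $d$ is prime to $\rho$. For $a$ divisible by $\rho_1\rho_2$, the element $w^a$ is a translation of length $a|d_1\rho_2-d_2\rho_1|\geq a$. Its length is therefore exactly $a$, and $(IwI)^a=Iw^aI$. Hence $\Phi^a$ has the same Hodge polygon as $w^a$. Letting $a$ grow and using \cite[Cor.~1.4.4]{Kat79}, we see that the slopes of $\Phi$ are $d_1/\rho_1$ and $d_2/\rho_2$, with multiplicities $\rho_1$ and $\rho_2$.

It follows that $\calM=\DD[1/p]|_X$ has two generic slopes, of multiplicities $n\rho_1=r_1$ and $n\rho_2=r_2$, and that $Z(\calM)=X\cap Z'$. Replacing $\calM$ by its dual if necessary, we can arrange that $r_1$ is the multiplicity of the smaller slope.
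\end{proof}

\end{document}
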